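\documentclass[11pt,reqno]{amsart}

\usepackage{amsthm,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\abs}[1]{\left\lvert {#1} \right\rvert}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\ff}{{\mathsf f}}
\newcommand{\gd}{{\mathsf g}}
\newcommand{\cc}{{\mathsf c}}
\newcommand{\st}{{\mathrm{st}}}
\newcommand{\en}{{\mathrm{en}}}
\newcommand{\nl}{{\mathrm{nul}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scl}{scl}

\begin{document}

\title[Irrational scl in cyclic HNN extensions of free groups]{Irrational
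stable commutator length in cyclic HNN extensions of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Stable commutator length (scl) is rational in free groups and in the
Baumslag--Solitar groups $\langle\, a,t \mid ta^mt^{-1}=a^\ell \,\rangle$.
We show that rationality fails once the two powers of $a$ are replaced by
two words in a free group $F$. For every real quadratic field $K$ we
construct a hyperbolic one-relator group
$\langle\, F,t \mid tut^{-1}=v \,\rangle$ and an element whose scl is an
irrational number in $K$. Thus the rationality theorems of Calegari,
Clay--Forester--Louwsma and Chen extend neither to graphs of free groups with
cyclic edge groups nor to one-relator groups.

The value is computed exactly. It is approached by surfaces containing larger
and larger hierarchical disks, and the matching lower bound comes from an
angle structure corrected by a potential that decays geometrically with the
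winding number.
\end{abstract}

\maketitle

\section{Introduction}

Most exact computations of stable commutator length rest on linear
programming. Calegari \cite{Cal:free} showed in this way that scl is rational
in free groups, and the method has been carried over to several kinds of free
products and amalgams \cite{Cal:sails,Walker,Susse,Chen:free}. Clay, Forester
and Louwsma \cite{CFL} took up the Baumslag--Solitar groups. They found that
winding numbers around the edge circle make the natural programming problem
infinite-dimensional, and they overcame this for elements of alternating
$t$--shape. Chen \cite{Chen:graphs} then proved that scl is rational in every
group acting on a tree with cyclic vertex and edge stabilizers.

The natural class containing both free groups and Baumslag--Solitar groups is
that of \emph{graphs of free groups with cyclic edge groups}. There is some
evidence for rationality in this class. The Gromov norm on second homology is
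piecewise rational linear \cite{Cal:surface}, and non-filling curves on
surfaces have rational scl \cite{FM}. Moreover, the published examples of
irrational values look quite different. Those of Zhuang \cite{Zhuang} and
Heuer--L\"oh \cite{HL} are read off from rotation numbers in central
extensions, and those of Heuer \cite{Heuer} use infinite presentations.

The purpose of this paper is to show that rationality nevertheless fails in
this class, already for one vertex group and one edge. The infinitely many
winding numbers met in \cite{CFL} are in general a real obstruction.

\subsection*{Stable commutator length in cyclic HNN extensions}

\begin{theorem}[Theorem \ref{th:value} and Corollary \ref{cor:element}]
\label{th:main}
Let $K$ be a real quadratic field. There are a finitely generated free group
$F$ and words $u,v\in F$ such that the one-relator group
\[ G \ = \ \langle\, F,t \mid tut^{-1}=v \,\rangle \]
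is hyperbolic and contains an element $g\in[G,G]$ with
$\scl(g)\in K\setminus\Q$.
\end{theorem}

The relator can be taken to satisfy $C'(1/6)$, with every piece a single
letter. The element $g$ has no extremal surface, and $\scl(g)$ is not the
value of any finite rational linear programming problem. Elements without
extremal surfaces occur in Baumslag--Solitar groups as well \cite{CFL}, but
there the value stays rational.

\subsection*{Where the irrational number comes from}

An admissible surface decomposes into \emph{bands}, which cross the annulus
of the HNN extension, and a ribbon graph mapping to the rose for $F$. The two
sides of a band must have the same length. We choose $u$ and $v$ so that the
cheapest ribbon graphs are built around rooted trees of valence $d+1$. A band
that passes over a vertex of height $h$ on one side is to pass, on its other
side, over the root of a new tree of height $h-1$. Iterating this rule
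produces large disks resembling horoballs. If $r_h$ and $n_h$ count the roots
and the other vertices of height $h$, then
\[ n_{h-1}=d\,n_h+(d+1)\,r_h, \qquad r_h=(d-1)\,n_{h+1}+d\,r_{h+1}. \]
The characteristic equation of this recurrence is $z^2-2dz+1=0$. In the
limit, the number of shortest bands per leaf is $\sqrt{(d-1)/(d+1)}$, and we
arrange for scl to measure this ratio.

Two things have to be proved. The first is that a list of vertex types
satisfying suitable angle conditions can be realized by two words, in such a
way that every other vertex is more expensive by a definite amount. We
prescribe the Whitehead graph of the words as part of a Cayley graph of a
finite quotient of a small cancellation group (Sections \ref{sec:types}
through \ref{sec:surfaces}). The second is that no other arrangement of the
listed vertices does better than the horoballs. For this we give a band of
length $2h$ the price $z^{h-1}$ on one side and $-z^{h-1}$ on the other
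(Section \ref{sec:lower}). The surfaces are built in Section \ref{sec:upper}.

The decomposition of surfaces follows \cite{CFL,Chen:graphs} and Culler
\cite{Culler}. The use of angles descends from Gersten's weight test
\cite{Gersten}; see \cite{Marchand} for angle structures in the study of scl.
We also use a device of Rips \cite{Rips}. The way in which our trees are
prevented from closing up is analogous to the imbalance behind the aperiodic
tilings of Block and Weinberger \cite{BW}.

\section{Preliminaries}

\subsection*{Stable commutator length}
Let $\gamma_1,\dots,\gamma_k$ be loops in a space $X$ representing elements of
infinite order in $\pi_1(X)$, and let $C=\sum c_i\gamma_i$ with positive
integers $c_i$. An \emph{admissible surface} of degree $n\geq 1$ for $C$ is a
compact oriented surface $S\to X$ without closed components, whose boundary
covers the loops positively and has total degree $nc_i$ over $\gamma_i$. No
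component of $S$ is a disk. One has
\[ \scl(C) \ = \ \inf_S \frac{-\chi(S)}{2n}; \]
see \cite[Chapter 2]{Cal:scl}. A surface attaining the infimum is
\emph{extremal}. Chains can be traded for elements by the self-product
formula.

\begin{lemma}[{\cite[Theorem 2.101]{Cal:scl}, \cite[Section 2]{CH:raag}}]
\label{lem:selfproduct}
If $g_0,\dots,g_k\in G$ have infinite order, then in
$G*\langle s_1,\dots,s_k\rangle$
\[ \scl\bigl(g_0\,s_1g_1s_1^{-1}\cdots s_kg_ks_k^{-1}\bigr)
   \ = \ \scl_G(g_0+\dots+g_k)+\frac k2 . \]
\end{lemma}

\subsection*{Small cancellation}
A group with a finite $C'(1/6)$ presentation is hyperbolic. By Greendlinger's
lemma, every non-empty reduced word representing the identity contains more
than half of a cyclic permutation of a relator or its inverse
\cite[Chapter V]{LS}. We need one deep fact.

\begin{theorem}[Wise \cite{Wise}, Agol \cite{Agol}]\label{th:rf}
A group with a finite $C'(1/6)$ presentation is residually finite.
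\end{theorem}

\section{Vertex types}\label{sec:types}

This section is purely combinatorial. Fix an odd integer $d\geq 31$ and put
\[ \lambda=\frac1{13d-11},\qquad \eps=\frac{\lambda}{41},\qquad
   M=\frac{106}{\eps}. \]
Note that $1/\eps$ is an even integer.

\subsection*{Junctions and corners}
There are fifteen \emph{junctions}. Twelve are the \emph{curve junctions}
$p_i$ and $q_i$, whose index $i\in\Z/6$ is called the \emph{phase}. The others
are the \emph{filler} $\ff$, the \emph{guard} $\gd$ and the \emph{counter}
$\cc$. Their \emph{angles} are
\begin{gather*}
\theta(p_2)=(6d-5)\lambda,\qquad \theta(p_i)=\lambda\quad(i\neq2),\qquad
\theta(q_i)=1-d\lambda,\\
\theta(\ff)=\theta(\gd)=\theta(\cc)=\eps .
\end{gather*}
Each angle is an odd multiple of $\eps$, and
\begin{equation}\label{eq:angles}
2\theta(p_2)+(d-1)\lambda=1,\qquad \theta(q_i)+d\lambda=1,\qquad
\sum_{i\in\Z/6}\bigl(\theta(p_i)+\theta(q_i)\bigr)=6 .
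\end{equation}

The junctions are joined by directed \emph{letters}. There are \emph{curve
letters} from $p_i$ to $p_{i+1}$ and from $q_i$ to $q_{i+1}$. At every
junction there is also one \emph{boundary letter}, from that junction to
itself. Its \emph{coefficient} is $2$ at a curve junction or at $\gd$, is $1$
at $\cc$, and is $M$ at $\ff$. A letter has an \emph{out-arm} at its initial
junction and an \emph{in-arm} at its terminal junction.

A \emph{corner} at a junction $e$ consists of an in-arm and an out-arm at $e$,
and has angle $\theta(e)$. Each of $\ff,\gd,\cc$ has one corner, denoted by the
same symbol. A curve junction $e$ has four:
\begin{itemize}
\item the \emph{through} corner $e$, which arrives and leaves by curve
letters;
\item $e^\st$, which arrives by the boundary letter and leaves by a curve
letter;
\item $e^\en$, which arrives by a curve letter and leaves by the boundary
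letter;
\item $e^\nl$, which arrives and leaves by the boundary letter.
\end{itemize}

A \emph{vertex type} is a cyclic sequence of corners, and its angle is the sum
of their angles. Between two consecutive corners there is a \emph{slot}. We
record it as the pair $(x,y)$, where $x$ is the letter leaving the first
corner and $y$ is the letter arriving at the second. The \emph{dual} slot is
$(y,x)$. An edge of a ribbon graph will always join two dual slots.

If $x$ and $y$ are both curve letters, we write the slot as $[e,e']$, where
$e$ and $e'$ are the junctions of the two corners. Its dual is $[e'-1,e+1]$,
where $\pm1$ shifts the phase. The \emph{child slots} are
\[ [p_i,p_j]\ \ (i,j\text{ both even, or }j=i-1),\qquad
   [q_i,p_0],\qquad [p_0,q_i]. \]
Their duals, the \emph{parent slots}, are
\[ [p_i,p_j]\ \ (i,j\text{ both odd, or }j=i+3),\qquad
   [p_{-1},q_i],\qquad [q_i,p_1]. \]
No slot is both a child slot and a parent slot.

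\subsection*{The list of types}
Below, $\ff^*$ stands for a non-empty string of fillers. Unless another angle
is specified, its length is chosen to give the type angle $1$.
\begin{itemize}
\item \emph{Nodes}: all sequences $(e_0,\dots,e_d)$ of through corners, of
angle $1$, such that $e_1,\dots,e_{d-1}\in\{p_0,p_2,p_4\}$, the slots
$[e_{k-1},e_k]$ for $1\leq k\leq d$ are child slots, and $[e_d,e_0]$ is a
parent slot. The corners $e_1,\dots,e_{d-1}$ are \emph{apexes}.
\item \emph{Roots}: $(q_i,p_0,\dots,p_0)$ with $i$ even and $d$ copies of
$p_0$. All $d+1$ slots are child slots, and all corners are \emph{apexes}.
\item \emph{Leaves}: one for each parent slot, which lies between the last
corner and the first. For $[p_i,p_j]$, $[p_{-1},q_i]$ and $[q_i,p_1]$ they
are respectively
\[ (p_j^\en,\ff,\cc,\ff^*,p_i^\st),\qquad
   (q_i,\ff,\cc,\ff^*,p_{-1}^\st),\qquad
   (p_1^\en,\ff,\cc,\ff^*,\gd,q_i). \]
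\item \emph{Terminals}: $(e^\st,\ff^*)$, $(e^\en,\ff^*)$ and $(e^\nl,\ff^*)$
for every curve junction $e$, and the \emph{guarded terminals}
$(q_i^\st,\gd,\ff^*)$.
\item \emph{Blanks}: $(\gd,\ff^*)$ and $(\ff^*)$.
\item \emph{Caps}: $(\gd,q_i,\ff^*)$ with $i$ even, of angle $1-2\eps$.
\item \emph{Patches}: $(p_i,\ff^*)$, of angle $2$.
\end{itemize}
All types except patches are called \emph{good}. Every apex has even phase.

\begin{lemma}\label{lem:types}
The types above exist, and each has an even number of corners, at least $32$.
Every parent slot occurs in some node.
\end{lemma}

\begin{proof}
Roots have angle $1$ by \eqref{eq:angles}. In a type that contains fillers,
the corners at curve junctions have total angle at most $1-(d-1)\lambda$, so
there is room for more than $32$ corners of angle $\eps$. The number of
corners is even because each corner has angle an odd multiple of $\eps$, while
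the total is an even multiple.

The slots $[p_{-1},q_i]$ and $[q_i,p_1]$ occur in the nodes
$(q_i,p_0,\dots,p_0,p_{-1})$ and $(p_1,p_0,\dots,p_0,q_i)$. For a parent slot
$[p_i,p_j]$ take $e_0=p_j$ and $e_d=p_i$. Let $e_1=p_{j-1}$ if $j$ is odd and
$e_1=p_0$ otherwise. Let $e_{d-1}=p_{i+1}$ if $i$ is odd and $e_{d-1}=p_0$
otherwise. At most two of these four corners equal $p_2$. Choose the remaining
corners from $\{p_0,p_2\}$ so that $p_2$ occurs exactly twice. The angle is
then $1$ by \eqref{eq:angles}.
\end{proof}

\section{The group and the chain}\label{sec:group}

\subsection*{An auxiliary group}
Number the corners of each type $\tau$ consecutively from $0$. Let $A$ be the
vector space over $\Z/3$ with a basis element $b_{\tau,k}$ for each corner $k$
of each type $\tau$. Elements of $A$ are called \emph{labels}.

The group $\Pi$ has a generator $x_a$ for each arm $x$ and each label $a$. The
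\emph{word} of a corner $(x,y)$ with label $a$ is $x_ay_a$. For each type
$\tau$ and each $(\alpha,\beta)\in A^2$, give corner $k$ of $\tau$ the label
\begin{equation}\label{eq:labels}
\alpha+b_{\tau,k}\ \ (k\text{ even}),\qquad
\beta+b_{\tau,k}\ \ (k\text{ odd}),
\end{equation}
and take the product of the words of the corners as a relator. The relators
are positive words of length at least $64$.

Once $\tau$ and $k$ are known, the labels of corners $k$ and $k+1$ determine
$(\alpha,\beta)$, and every pair of labels occurs exactly once. The labels of
corners $k$ and $k+2$ differ by $b_{\tau,k+2}-b_{\tau,k}$, which determines
$\tau$ and $k$. Five consecutive generators in a relator meet three
consecutive corners. Hence every piece has length at most $4$, and the
presentation satisfies $C'(1/6)$.

For an arm $x$ at the junction $e$, define \emph{weights}
\[ w(x_a)=\frac{\theta(e)}2,\qquad w(x_a^{-1})=\frac12-\frac{\theta(e)}2 . \]
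All weights are at least $\eps/2$, and those at curve junctions are at least
$\lambda/2$. The weight of a word is the sum of the weights of its terms.
Thus the weight of a relator is the angle of its type, and lies in
$[1-2\eps,2]$.

\begin{lemma}\label{lem:light}
A non-empty cyclically reduced word that is trivial in $\Pi$ either is a cyclic
permutation of a relator or has weight at least $3/2$.
\end{lemma}

\begin{proof}
Take a reduced van Kampen diagram for the word, and suppose first that it is
a disk. Let $n_+$ cells read relators and $n_-$ cells read their inverses.
The relators are positive words, so two cells that share an edge have opposite
signs. If $n_-=0$ there is therefore only one cell, and the word is a relator.

Assume $n_-\geq1$. Let $I$ be the number of interior edges, and let $J$ be the
number of boundary edges on negative cells. The lengths of the negative cells
add up to $I+J$. Each interior edge contributes $1/2$ to the total weight of
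the cells, and the inverse of a relator $r$ has weight $\abs r/2-w(r)$. Hence
the boundary has weight
\[ \sum_{\text{positive}}w(r)-\sum_{\text{negative}}w(r)+\frac J2
   \ \geq \ \frac{n_+}2-2n_-+\frac J2 . \]
Erase the interior vertices of valence two, leaving $E$ interior arcs and $V$
interior vertices. These vertices have even valence, so $4V\leq 2E$. Since
$n_++n_--E+V=1$, we get $E\leq2(n_++n_-)$. Each arc is a piece, so
\[ 64\,n_- \ \leq \ I+J \ \leq \ 8(n_++n_-)+J . \]
Thus $n_+\geq 7n_--J/8$, and the weight is at least $3n_-/2$.

If the diagram is not a disk then it contains at least two maximal disks,
because the word is cyclically reduced. By the first part, each contributes at
least $1-2\eps$ to the weight.
\end{proof}

Put $R=3/\eps$, and fix three distinct labels $a_0,a_1,a_2$. For
$e\in\{p_0,q_0\}$, let $c_{e,a}$ be the word of the through corner $e$ with
label $a$, and put $y_{e,i}=c_{e,a_i}c_{e,a_0}^{-1}$ for $i=1,2$.

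\begin{lemma}\label{lem:quotient}
There is a homomorphism from $\Pi$ to a finite group $Q$ of even order such
that:
\begin{enumerate}
\item a word of length at most $R$ that is trivial in $Q$ is trivial in $\Pi$;
\item for each $e\in\{p_0,q_0\}$, the elements $y_{e,1}$ and $y_{e,2}$
generate $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Add to the presentation a generator $s$ and the relator $s^{2R+2}$. For each
generator $x$, including $s$, and each $e\in\{p_0,q_0\}$, add the cyclic
reduction of
\[ x\prod_{i=1}^{100}y_{e,1}\,y_{e,2}^{\,k+i}, \]
where $k=k(x,e)$ is large and the ranges of exponents are disjoint. As in
\cite{Rips}, these relators have small overlaps with themselves and with each
other, and we may take their lengths to exceed $2R$. They contain no positive
or negative subword of length $5$. So the new group $\Pi'$ still satisfies
$C'(1/6)$.

Dehn's algorithm, applied to a word of length at most $R$, never uses a new
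relator. Hence such a word in the generators of $\Pi$ is trivial in $\Pi'$
only if it is trivial in $\Pi$. By Greendlinger's lemma, $s^{R+1}$ is an
involution in $\Pi'$. Theorem \ref{th:rf} gives a finite quotient $Q$ of
$\Pi'$ in which every non-trivial element of length at most $R+1$ survives.
It has the required properties.
\end{proof}

In particular, no non-empty reduced word of length at most $4$ is trivial in
$Q$. Put $N=\abs A\abs Q$.

\subsection*{The words}
Let $\Gamma$ be a rose whose half-edges are the elements of $Q$, paired in any
way, and let $F=\pi_1(\Gamma)$. A \emph{lifted junction} is a triple
$(e,a,h)$, with $e$ a junction, $a\in A$ and $h\in Q$. It has a copy of each
arm of $e$. We attach an in-arm $x$ to the half-edge $hx_a^{-1}$ and an
out-arm $y$ to the half-edge $hy_a$. The arms of one lifted junction are
attached to distinct half-edges.

Fix a letter and a directed edge of $\Gamma$. There are $\abs A$ copies of the
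out-arm of the letter at the initial half-edge, and $\abs A$ copies of its
in-arm at the terminal half-edge. We match them by a bijection, and call each
matched pair a \emph{lifted letter}. It runs once along the edge, from one
lifted junction to another.

For boundary letters the bijections are arbitrary. For the curve letters
between the $p_i$ we choose them as follows. Form a directed graph whose
vertices are the pairs consisting of such a letter and a directed edge of
$\Gamma$. Its edges are the lifted junctions over the $p_i$, each running from
the pair that arrives at it to the pair that leaves it. Every vertex has
in-degree and out-degree $\abs A$. The pairs arriving at $p_0$ by the
half-edges $h$ and $hy_{p_0,i}$ have a common neighbor, so the graph is
connected by Lemma \ref{lem:quotient}(2). An Eulerian circuit determines
bijections for which these lifted letters form a single closed path $u$. In the
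same way the $q_i$ give a closed path $v$. Both paths are cyclically reduced
and have length $6N$.

Base $u$ and $v$ at lifted junctions of phase $0$, and attach an annulus to
$\Gamma$ along $u$ and $v^{-1}$. The resulting complex $X$ has fundamental
group
\[ G \ = \ \langle\, F,t\mid tut^{-1}=v^{-1}\,\rangle . \]
A fiber of the annulus joins the lifted junction $k$ steps after the base
point of $u$ to the one $k$ steps before the base point of $v$. We call these
junctions \emph{opposite}. Their phases are $k$ and $-k$.

\begin{lemma}\label{lem:hyperbolic}
Every piece of the relator $tut^{-1}v$ is a single letter. In particular $G$
is hyperbolic.
\end{lemma}

\begin{proof}
A through corner with word $x_ay_a$ joins two half-edges $h$ and $hx_ay_a$.
Since $Q$ has no relation of length at most $4$, the unordered pair of
half-edges determines the lifted junction. So no word of length two occurs
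twice in $u^{\pm1}$ and $v^{\pm1}$. The subwords of length two that involve
$t^{\pm1}$ are distinct because $u$ and $v$ are cyclically reduced.
\end{proof}

\subsection*{The chain}
The lifted boundary letters fit together into loops in $X$. On arriving at a
lifted junction over $\ff$, $\gd$ or $\cc$, a loop leaves by the out-arm of
that junction. On arriving at a lifted curve junction, it crosses the annulus
along the fiber and leaves by the boundary out-arm of the opposite junction.
All letters on a loop have the same coefficient. Let $C$ be the sum of these
loops with their coefficients.

Each loop has infinite order in $G$. Those contained in $\Gamma$ are
non-empty and cyclically reduced. For the others, a boundary letter leaves a
lifted curve junction by a different half-edge from either curve letter. It is
therefore not homotopic to a path along $u$ or $v$ from that junction, and
Britton's lemma applies.

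\section{Surfaces in $X$}\label{sec:surfaces}

\subsection*{Transversality}

\begin{definition}
A \emph{diagram} $\D$ of degree $n$ is a finite ribbon graph mapping to
$\Gamma$, edges to edges, with the following structure.
\begin{itemize}
\item Its boundary is a union of lifted boundary letters and \emph{sides},
joined at lifted junctions. A side is a reduced path along $u$ or $v$, in
either direction. It is either an arc, possibly of length zero, or a whole
boundary cycle of non-zero length. An arc begins whenever a boundary letter
arrives at a lifted curve junction.
\item Each lifted boundary letter is traversed forwards only, and $n$ times
its coefficient in all.
\item The sides along $u$ are paired with the sides along $v$. Paired sides
run over opposite paths of the annulus, in opposite directions.
\end{itemize}
A pair of sides is a \emph{band}. Its \emph{length} is the signed length of
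either side. If the ribbon graph has $V$ vertices and $E$ edges, and there are
$B$ bands whose sides are arcs, put $\chi(\D)=V-E-B$.
\end{definition}

\begin{lemma}\label{lem:diagram}
Every admissible surface $S$ for $C$ yields a diagram $\D$ of the same degree
with $-\chi(\D)\leq-\chi(S)$. Every diagram $\D$ whose sides are all arcs
yields an admissible surface of the same degree with Euler characteristic
$\chi(\D)$.
\end{lemma}

\begin{proof}
Make $S$ transverse to the core of the annulus, keeping the boundary fixed, as
in \cite[Section 3]{CFL}. Compress along the circles in the preimage that have
degree zero, and discard closed components. This does not increase $-\chi$.
Tighten the map on the remaining circles and arcs. Removing a product
neighborhood of the preimage leaves a surface $S_1\to\Gamma$ whose boundary
has the form required in the definition. If $B$ is the number of arcs in the
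preimage, then $\chi(S)=\chi(S_1)-B$.

Now make $S_1$ transverse to the midpoints of the edges of $\Gamma$, and cut it
along the $E$ arcs in their preimage. Each resulting region has non-empty
boundary. So the total Euler characteristic of the regions is at most the
number $V$ of their boundary circles. Taking these circles as vertices and the
arcs as edges gives $\D$, with $\chi(S_1)\leq V-E$.

Conversely, thicken the ribbon graph and join the two sides of each band by a
rectangle mapping to the annulus.
\end{proof}

\subsection*{Angles}
At a corner of a diagram, the boundary arrives along one arm of a lifted
junction $(e,a,h)$ and leaves along another. Write $x_a$ for an arm $x$
traversed forwards and $x_a^{-1}$ for one traversed backwards. The corner then
has a reduced word of length two, and we define its angle to be the weight of
this word. For arms traversed forwards this agrees with Section
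\ref{sec:types}. Multiplying the half-edge of arrival by the word gives the
half-edge of departure. Hence the cyclic word read around a vertex $\nu$ is
trivial in $Q$. Let $\theta(\nu)$ be its weight, and put
\[ \rho \ = \ 12+(M+3)\Bigl(\frac12-\eps\Bigr). \]

\begin{lemma}\label{lem:gb}
A diagram of degree $n$ satisfies
$-\chi(\D)=\rho Nn+\sum_\nu\bigl(\theta(\nu)-1\bigr)$.
\end{lemma}

\begin{proof}
There are $2E$ corners, so $E-V$ equals $\sum_\nu(\theta(\nu)-1)$ plus the sum
of $1/4-w$ over all traversals of arms. This quantity changes sign when the
traversal is reversed.

The arms of the boundary letter at $e$ contribute $Nn(1/2-\theta(e))$ times
its coefficient. By the last identity in \eqref{eq:angles}, the terms from the
curve junctions add up to zero. The other three give $Nn(M+3)(1/2-\eps)$.

The same identity says that the curve arms on the two sides of a band
contribute zero over any six consecutive letters. So there is a function $U$
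on $\Z/6$ such that a band whose $u$--side runs from phase $i$ to phase $j$
contributes $U(j)-U(i)$, and closed bands contribute nothing. Each phase
occurs $2Nn$ times as a start and $2Nn$ times as an end. The total is
therefore zero, and $B=12Nn$.
\end{proof}

A vertex is \emph{good} if its word is a relator of a good type. It is a
\emph{fold} if it has two corners whose words are inverse to each other. All
other vertices are \emph{bad}. Folds have angle $1$. They involve only curve
letters, and each edge at a fold carries a letter traversed backwards. In
particular, no edge joins a fold to a good vertex.

\begin{lemma}\label{lem:bad}
Every bad vertex has angle at least $5/4$.
\end{lemma}

\begin{proof}
Suppose $\theta(\nu)<5/4$. The word of $\nu$ has length at most $R$, so it is
trivial in $\Pi$. Cancelling a generator against its inverse lowers the weight
by $1/2$. If the word is freely trivial and $\nu$ has $k$ corners, then the
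weight is $k/2$. Thus $k=2$ and $\nu$ is a fold. Otherwise, by Lemma
\ref{lem:light}, the cyclic reduction of the word is a relator, of weight at
least $1-2\eps$. So no cancellation has occurred, and the relator is not that
of a patch. Hence $\nu$ is good.
\end{proof}

The only vertices of angle less than $1$ are therefore the caps. It remains to
find out how many caps a diagram can have.

\section{The lower bound}\label{sec:lower}

\subsection*{An inequality for trees}
Put
\[ z=d-\sqrt{d^2-1},\qquad
   \kappa=\frac{1-z}{1+z}=\sqrt{\frac{d-1}{d+1}},\qquad \delta=1-\kappa . \]
Then $0<z<1/60$, and from $2dz=1+z^2$ one obtains
\begin{equation}\label{eq:z}
1-d\delta=z\kappa,\qquad \delta=z+z\kappa .
\end{equation}
For $l,r\in\{1,2,\dots,\infty\}$, with $z^\infty=0$, define
\begin{align*}
D(l,r)&=\begin{cases}\kappa z^{l-1}&\text{if }l=r,\\
   z^{l-1}+z^{r-1}&\text{otherwise,}\end{cases}\\
\phi(r,l)&=\begin{cases}z^{(r+l)/2-1}&\text{if $r,l$ are finite and }
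   r\equiv l \bmod 4,\\ 0&\text{otherwise.}\end{cases}
\end{align*}
Thus $\phi(r,r)=z^{r-1}$, while $\phi(r,l)\leq z^2(z^{r-1}+z^{l-1})$ when
$r\neq l$.

\begin{lemma}\label{lem:tree}
Given a sequence $l_1,r_1,\dots,l_m,r_m$ in $\{1,2,\dots,\infty\}$, put
\[ \Delta=\sum_{i=1}^mD(l_i,r_i)-\sum_{i=1}^{m-1}\phi(r_i,l_{i+1}). \]
\begin{enumerate}
\item If $m=d$ then $\Delta\geq D(l_1+1,r_m+1)$.
\item If $m=d+1$ then $\Delta+z\phi(r_m,l_1)\geq0$.
\end{enumerate}
Equality holds in both cases when the sequence is constant.
\end{lemma}

\begin{proof}
For a constant sequence with value $k$ we have $\Delta=z^{k-1}(1-m\delta)$, and
both equalities follow from \eqref{eq:z}.

Otherwise, divide the sequence into maximal constant runs. Suppose a run with
value $k$ contains $j$ of the pairs $(l_i,r_i)$ entirely and $j'$ of them in
part. It receives $(j\kappa+j')z^{k-1}$ from the terms $D$. It loses
$(j+j'-1)z^{k-1}$ to the terms $\phi$ inside it. The terms $\phi$ between
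different runs are covered by charging each run $z^2z^{k-1}$ at each end.
Hence
\[ \Delta \ \geq \ \sum_{\text{runs}}z^{k-1}(1-j\delta-2z^2), \]
and $j\leq m-1$ for every run.

If $m=d+1$, each factor in parentheses is at least $z\kappa-2z^2\geq0$. If
$m=d$, each is at least $z\kappa+\delta-2z^2\geq z$. In that case the first and
last runs are distinct, and together contribute at least
$z^{l_1}+z^{r_m}\geq D(l_1+1,r_m+1)$.
\end{proof}

\subsection*{Counting caps}
Fix a diagram $\D$. An edge is a \emph{tree edge} if it carries two curve
letters, both traversed forwards, and has a child slot at one end. This is its
\emph{upper} end, and the \emph{lower} end has a parent slot. The boundary of
the ribbon graph runs along a tree edge $\sigma$ once downwards and once
upwards. Let $l(\sigma)$ be the number of consecutive downward traversals of
tree edges that begin with the one of $\sigma$. Let $r(\sigma)$ be the number
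of consecutive upward traversals that end with the one of $\sigma$. These
numbers may be infinite.

If the lower end of $\sigma$ is a leaf then $l(\sigma)=r(\sigma)=1$. If it is a
node with child edges $\sigma_1,\dots,\sigma_d$, in order, then
$l(\sigma)=l(\sigma_1)+1$ and $r(\sigma)=r(\sigma_d)+1$.

We give \emph{prices} to certain corners of good vertices. At an apex, the
boundary comes up a tree edge $\sigma$ and goes down a tree edge $\sigma'$. The
price is $\phi(r(\sigma),l(\sigma'))$ if the apex lies on $u$, and
$z\phi(r(\sigma),l(\sigma'))$ if it lies on $v$. The corner $q_i$ of a cap has
price $1$. Let $\Sigma_u$ and $\Sigma_v$ be the total prices of the apexes on
$u$ and on $v$.

Let $L$ and $T$ be the numbers of leaves and caps. A \emph{bad corner} is a
corner of a bad vertex that lies at a curve junction. Let $\omega$ be the
number of bad corners.

\begin{lemma}\label{lem:vertices}
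We have $\Sigma_u-\Sigma_v\leq\kappa L+2\omega$.
\end{lemma}

\begin{proof}
Write $D(\sigma)=D(l(\sigma),r(\sigma))$, so that $0\leq D(\sigma)\leq2$. Add up
the inequalities of Lemma \ref{lem:tree} over all nodes and roots, together
with the equality $\kappa=D(\sigma)$ for the parent edge $\sigma$ of each leaf.
The terms $D(\sigma)$ cancel for every tree edge with two good ends. This
shows that $\Sigma_u-\Sigma_v-\kappa L$ is at most the sum of $D(\sigma)$ over
the tree edges whose upper end is good and whose lower end is not. Such a
lower end is not a fold, so the downward traversal arrives there at a bad
corner.
\end{proof}

\begin{lemma}\label{lem:bands}
We have $T+\Sigma_v-\Sigma_u\leq2\omega$.
\end{lemma}

\begin{proof}
The left side is the sum, over all bands, of the total price on the $v$--side
minus the total price on the $u$--side. We bound this difference by twice the
number of bad corners on the band.

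The list of types determines how a side that is an arc can pass through good
vertices only. Along $u$ there are three possibilities:
\begin{itemize}
\item it is a single corner $p_i^\nl$;
\item it joins two terminals and has length $1$;
\item it starts at a leaf, goes up $r$ tree edges to an apex, and goes down $l$
tree edges to a leaf, so that its length is $r+l$.
\end{itemize}
Along $v$, note that a curve letter paired with a filler letter can arrive at a
good vertex only at a corner $q_i^\en$. Likewise, a curve letter paired with a
guard letter can leave a good vertex only at a guarded terminal. So there are
four possibilities:
\begin{itemize}
\item it is a single corner $q_i^\nl$;
\item it joins two terminals and has length $1$;
\item it passes through a guarded terminal, a cap and a terminal, and has
length $2$;
\item it goes from a guarded terminal to a leaf, up $r$ tree edges to the apex
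of a root, down $l$ tree edges to a leaf, and on to a terminal, so that its
length is $r+l+2$.
\end{itemize}
Apexes and caps have even phase. Hence the midpoint of a side with an apex is
a junction of even phase exactly when $r\equiv l\bmod4$. In all seven cases,
then, a side of length $k$ has total price $z^{k/2-1}$ if $k\geq2$ is even and
the midpoint has even phase, and has total price $0$ otherwise.

The same inspection shows that after a priced corner, a side cannot reach a
priced corner again without first passing a bad corner.

Suppose a band has no bad corner. If its sides are arcs, they pass through
good vertices only, since an arc cannot end at a fold and no edge joins a fold
to a good vertex. The two sides have the same length, and their midpoints are
opposite, so their prices agree. If the sides are closed, they have no priced
corner at all. In both cases the difference is zero.

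Suppose a band has $j\geq1$ bad corners. Then its $v$--side has at most
$j+1\leq2j$ priced corners. All prices lie in $[0,1]$, so the difference is at
most $2j$.
\end{proof}

\begin{proposition}\label{prop:lower}
We have $\scl(C)\geq N(\rho/2-\eps\kappa)$.
\end{proposition}

\begin{proof}
Let $\D$ be a diagram of degree $n$. Lemmas \ref{lem:vertices} and
\ref{lem:bands} give $T\leq\kappa L+4\omega$. Every leaf contains a counter,
so $L\leq Nn$. A bad vertex has $\theta(\nu)-1\geq\theta(\nu)/5$ by Lemma
\ref{lem:bad}, and each bad corner has angle at least $\lambda=41\eps$.
Therefore
\[ \sum_\nu\bigl(\theta(\nu)-1\bigr) \ \geq \ -2\eps T+\frac{\lambda\omega}5
   \ \geq \ -2\eps\kappa Nn+\Bigl(\frac{41}5-8\Bigr)\eps\omega
   \ \geq \ -2\eps\kappa Nn . \]
Now apply Lemmas \ref{lem:gb} and \ref{lem:diagram}.
\end{proof}

\section{Constructing surfaces}\label{sec:upper}

\subsection*{Models}
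It suffices to work with the junctions and letters of Section
\ref{sec:types}, without lifting them. A \emph{model} of degree $n$ is a finite
ribbon graph whose vertices carry types from the list and whose edges join dual
slots, subject to the following conditions. Each boundary letter occurs $n$
times its coefficient. All sides are arcs. The sides are paired into bands, a
side from $p_i$ to $p_j$ being paired with a side of the same length from
$q_{-j}$ to $q_{-i}$.

\begin{lemma}\label{lem:lift}
If there is a model of degree $n$ with $T$ caps and $P$ patches, then
\[ \scl(C) \ \leq \ N\Bigl(\frac\rho2+\frac{P-2\eps T}{2n}\Bigr). \]
\end{lemma}

\begin{proof}
Take a copy of each vertex for every $(\alpha,\beta,h)\in A^2\times Q$. Label
its corners by \eqref{eq:labels}. Place the slot before corner $0$ at the
half-edge $h$, and place the following slots by multiplying successively by
the words of the corners. This is consistent because the relator is trivial
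in $Q$. Each corner now lies at a lifted junction.

A lift of a slot is a pair of lifted letters, one leaving and one arriving by
the same half-edge. It is determined by this half-edge and the labels of the
two adjacent corners. So each lift of a given slot occurs in exactly one of
the copies. Interchanging the two letters is a bijection onto the lifts of the
dual slot. Hence each edge of the model determines a perfect matching between
the copies of its two ends, and we obtain a ribbon graph mapping to $\Gamma$.

The copies of a given corner use each lifted junction over its junction
exactly $\abs A$ times. Consequently each lifted boundary letter occurs
$n\abs A$ times its coefficient. Also, each side of the model lifts to
$\abs A$ copies of every path along $u$ or $v$ with the same length and initial
phase. The lifted sides can therefore be paired. The result is a diagram of
degree $n\abs A$ with
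$\sum_\nu(\theta(\nu)-1)=\abs A^2\abs Q\,(P-2\eps T)$. Apply Lemmas
\ref{lem:gb} and \ref{lem:diagram}.
\end{proof}

\subsection*{The value}

\begin{theorem}\label{th:value}
The chain $C$ satisfies
\[ \scl(C) \ = \ N\biggl(\frac\rho2-\eps\sqrt{\frac{d-1}{d+1}}\biggr). \]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lower} and Lemma \ref{lem:lift}, it is enough to find
models with $T/n\to\kappa$ and $P/n\to0$.

\emph{Step 1: the trees.} By Lemma \ref{lem:types}, starting from any root we
can attach nodes to all child slots, level by level, and finish with leaves at
any distance $h\geq1$ from the root. Complete the $q$--side with a guarded
terminal and a terminal. Call the result a \emph{tree of height $h$}. Its
$q$--side has length $2h+2$, with midpoint at the root. Each of its $p$--sides
has length $2i$ for some $1\leq i\leq h$, and has an apex as midpoint.

Begin with one tree of height $H\geq2$. Pair each $p$--side of length $2i$ and
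midpoint $p_j$ with a new $q$--side of midpoint $q_{-j}$, as follows. If
$i\geq2$, use a new tree of height $i-1$, and treat its $p$--sides in the same
way. If $i=1$, use a cap together with a guarded terminal and a terminal. The
heights decrease, so the process stops. Finally, pair the $q$--side of the
first tree with a $p$--side made of two terminals and $P=2H+1$ patches.

Let $n$ be the number of leaves and $T$ the number of caps. Then $n\geq d^H$.
At every node and root the sequence in Lemma \ref{lem:tree} is constant. Summing
the equalities gives $\Sigma_u-\Sigma_v=\kappa n$. The prices on the two sides
of each band agree, except on the band with the patches, where they are $0$
and $z^H$. Hence
\[ T \ = \ \kappa n+z^H . \]
So $T/n\to\kappa$ and $P/n\to0$ as $H\to\infty$. It remains to complete this
partial ribbon graph to a model without adding leaves, caps or patches.

\emph{Step 2: the crossings.} A tree has one more leaf than it has $p$--sides,
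so at most $n$ bands have been made. Let $S_i$ and $E_i$ be the numbers of
$p$--sides starting and ending at $p_i$. Since $\sum S_i=\sum E_i\leq n$, there
are integers $0\leq x_i\leq n$ with $x_i-x_{i-1}=E_i-S_i$. Add $x_i$ bands of
length $1$ starting at $p_i$, and $2n-S_i-x_i$ bands of length $0$ at $p_i$,
with all their sides made of unguarded terminals. Now exactly $2n$ sides start,
and $2n$ sides end, at each of the twelve curve junctions.

\emph{Step 3: guards and fillers.} There are exactly $n$ counters. Each band of
Step 1 uses two guards, so adding blanks $(\gd,\ff^*)$ brings the number of
guards to $2n$. At this point there are at most $2n$ roots, nodes and leaves,
at most $n$ patches and $2n$ blanks, and at most four other vertices for each
of the $12n$ bands. Each vertex has at most $2/\eps$ corners, so there are at
most $Mn$ fillers. Take $1/\eps$ disjoint copies of everything, and replace
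$n$, $T$ and $P$ by the corresponding multiples. Adding blanks $(\ff^*)$ then
brings the number of fillers to exactly $Mn$.

\emph{Step 4: the remaining edges.} All slots involving a curve letter have
been joined. Every other slot has the form $(x,\ff)$ or $(\ff,x)$, where $x$
is a boundary letter and $\ff$ denotes the filler letter. For $x\neq\ff$, the
letter $x$ leaves as many corners as it arrives at, and the edges made so far
use equally many of its departures and arrivals. So the free slots $(x,\ff)$
and $(\ff,x)$ are equal in number, and we join them in any way. The number of
slots $(\ff,\ff)$ is even, because every vertex has even valence, and we pair
these off as well. This completes the model.
\end{proof}

\begin{corollary}\label{cor:element}
For every real quadratic field $K$ there are a hyperbolic group of the form
$\langle\,F,t\mid tut^{-1}=v\,\rangle$, with $F$ free of finite rank, and an
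element $g$ of its commutator subgroup with $\scl(g)\in K\setminus\Q$.
\end{corollary}

\begin{proof}
Write $K=\Q(\sqrt m)$. Pell's equation $d^2-my^2=1$ has arbitrarily large
solutions, and if $d$ occurs in a solution then so does the odd number
$2d^2-1$. So we may choose $d\geq31$ odd with $\Q(\sqrt{d^2-1})=K$. The numbers
$N$, $\rho$ and $\eps$ are rational, so Theorem \ref{th:value} gives
$\scl(C)\in K\setminus\Q$.

The loops of $C$ have infinite order. By Lemma \ref{lem:selfproduct}, some
element of the free product of $G$ with a free group of finite rank has scl in
$K\setminus\Q$. A power of this element lies in the commutator subgroup. The
free product has the same relator as $G$, with $F$ enlarged, and is hyperbolic
by Lemma \ref{lem:hyperbolic}. Rename $v^{-1}$ as $v$.
\end{proof}

\begin{remark}
The element $g$ necessarily acts hyperbolically on the Bass--Serre tree. For
an element of a vertex group, scl is an infimum of vertex group norms over
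chains in the edge groups \cite[Theorem 6.2]{CH:gap}, and so it is rational
here by \cite{Cal:free}.
\end{remark}

\begin{remark}
The rank of $F$ is very large, and we have no useful bound for it, since $Q$
comes from Theorem \ref{th:rf}. The argument depends on the freedom to
prescribe the Whitehead graph of $u$ and $v$. It says nothing about closed
surface groups, or about doubles of free groups, where the words on the two
sides of the annulus coincide.
\end{remark}

\end{document}
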